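\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dd}{\mathsf d}
\newcommand{\nn}{\mathsf n}
\newcommand{\mm}{\mathsf m}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\fm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}

\title[Quantum ergodicity with a power saving]{Quantum ergodicity with a power saving, and entropy at almost every frequency}
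\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a hyperbolic surface of finite area, for $\frac12<\eta\le1$, all but $o(\lambda^{\eta+\eta^2})$ of the eigenfunctions of the pseudo-Laplacian (of the Laplacian, if the surface is compact) with frequency at most $\lambda$ have limiting entropy at least $\eta$. This gives quantum ergodicity with a power saving. At almost every frequency, it raises the entropy bound $\frac12$ to $\frac{\sqrt5-1}{2}$ for every eigenfunction.
\end{abstract}

\maketitle

When the geodesic flow is ergodic, the eigenfunctions that fail to equidistribute in phase space form a set of density zero. In negative curvature, Rudnick and Sarnak \cite{RS} conjectured that there are no exceptions at all. Two questions lie between these statements: how many exceptions can there be, and how concentrated can they be?

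The density theorem is due to Shnirelman \cite{Sh}, Zelditch \cite{Ze1} and Colin de Verdi\`ere \cite{CdV2}, and Zelditch \cite{Ze3} obtained logarithmic rates. On the second question, Anantharaman \cite{An1} and Anantharaman--Nonnenmacher \cite{AN} showed that the semiclassical measures of a compact hyperbolic surface have entropy at least $\frac12$, the maximum being $1$. Dyatlov--Jin \cite{DJ} showed that they have full support. The value $\frac12$ comes from following waves of frequency $\lambda$ for a time $2\log\lambda$, and it is attained for quantum cat maps \cite{FND}.

On surfaces with cusps, mass may also escape to infinity. Quantum ergodicity is known for Eisenstein series and cusp forms taken together \cite{Ze2,BZ}. Studnia \cite{St} proved it for the pseudo-Laplacian $\Delta_c$ of Colin de Verdi\`ere \cite{CdV1}, and his paper is our starting point. On the modular surface, Eisenstein series and Hecke eigenforms equidistribute \cite{LS,Li2,So}. Escape of mass on general surfaces is the subject of recent work of Cohen--Li--Tao \cite{CLT}. It uses an uncertainty principle of Cohen--Dyatlov \cite{CD}, which gains a small non-explicit power over the volume bound; work in progress on entropy is announced in \cite{CD}.

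In this work we treat the two questions together. Let $X$ be a connected, complete, oriented hyperbolic surface of finite area. If $X$ is compact, $\Delta_c$ means $\Delta$. Let $\cM$ be the set of flow-invariant measures $\mu$ on $S^*X$ of total mass $|\mu|\le1$. We put
\[
H(\mu)=|\mu|\,h_{\rm KS}\big(\mu/|\mu|\big)+\tfrac12\,(1-|\mu|),\qquad H(0)=\tfrac12 .
\]
This is the Kolmogorov--Sinai entropy, the escaped mass being counted with the entropy $\frac12$ of a cusp. We have $H\le1$, with equality only for the Liouville probability measure $\mu_L$. Our main result is the following.

\begin{thm}\label{main}
Let $(u_j)$ be an orthonormal family of eigenfunctions of $\Delta_c$, with eigenvalues $\frac14+\lambda_j^2$, $\lambda_j>0$. For every $\eta\in(\frac12,1]$ there is a set of indices $\cE$ with
\[
|\{j\in\cE:\lambda_j\le\lambda\}|=o\big(\lambda^{\eta+\eta^2}\big)
\]
such that every semiclassical measure $\mu$ of $(u_j)_{j\notin\cE}$ belongs to $\cM$ and satisfies $H(\mu)\ge\eta$.
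\end{thm}

The total number of eigenvalues is of order $\lambda^2$, so the case $\eta=1$ is quantum ergodicity. Taking $\eta$ close to $1$ gives a power saving. We write $h_j=\lambda_j^{-1}$.

\begin{thm}\label{power}
Let $a\in S^0(T^*X)$ be compactly supported in space and let $\eps>0$. There is $\kappa>0$ such that
\[
\Big|\Big\{j:\ \lambda_j\le\lambda,\ \Big|\langle\Op_{h_j}(a)u_j,u_j\rangle-\int_{S^*X}a\,d\mu_L\Big|\ge\eps\Big\}\Big|=O(\lambda^{2-\kappa}).
\]
\end{thm}

When $\eta+\eta^2=1$, there are fewer exceptions than unit intervals of frequencies. This leads to a statement on all eigenfunctions, with no choice of basis. A \emph{mode} is a linear combination of $L^2$ eigenfunctions and Eisenstein series of the same frequency. It is truncated and normalized as in Section \ref{pseudo}.

\begin{thm}\label{golden}
There is a set $\mathcal G\subset\N$ of density one with the following property. For any sequence of modes whose frequencies tend to infinity and have integer part in $\mathcal G$, every semiclassical measure $\mu$ belongs to $\cM$ and satisfies
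\[
H(\mu)\ge\frac{\sqrt5-1}{2}=0.618\ldots
\]
In particular $|\mu|\ge\sqrt5-2$, and the closed geodesics carry a mass at most $\frac{3-\sqrt5}{2}=0.381\ldots$
\end{thm}

Some comments are in order. We do not prove quantum unique ergodicity, and we use constant curvature throughout. Unlike an uncertainty principle, our method says nothing about one given frequency. In exchange it follows waves for a time between $\frac52\log\lambda$ and $3\log\lambda$. A count at time $2\log\lambda$ would give the exponent $2\eta$ in place of $\eta+\eta^2$, hence only $\frac12$ in Theorem \ref{golden}. To our knowledge, Theorems \ref{main} and \ref{golden} are new for compact surfaces too.

Several ideas come from earlier work. The expansion in words is that of \cite{An1,AN}, where complex interpolation also appears, through the entropic uncertainty principle. Anantharaman \cite{An2} used classical large deviations to count eigenvalues of damped waves with a power saving. Hilbert--Schmidt bounds at logarithmic times were used to count resonances by Dyatlov \cite{Dy} and, with an average over the frequency, by Soares \cite{Soa}. For cat maps, Kurlberg--Rudnick \cite{KR} proved equidistribution for almost all values of the Planck constant, by arithmetic methods.

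The proof has three steps.

\noindent 1) We count pairs of long geodesic segments which have nearly the same endpoints and whose lengths agree up to $\lambda^{-1}$. Moving one end along a horocycle changes the difference of the lengths, so such pairs are rare until time $3\log\lambda$.

\noindent 2) We replace the wave group by an explicit convolution operator on $S^*X$. When all frequencies of size $\lambda$ are taken together, only the pairs from step 1 interfere. This bounds the Hilbert--Schmidt norm of the part of the propagator that follows unlikely trajectories.

\noindent 3) A large family of eigenfunctions is almost annihilated by these parts. At such long times they are far from being projectors, but the Phragm\'en--Lindel\"of principle still yields a bound on matrix elements.

Cusps add two difficulties. Geodesics may differ only by their winding around a cusp. Moreover, a truncated Eisenstein series may leak out of the surface in logarithmic time. The first point is handled in Section \ref{geod} and the second in Section \ref{cusp}.

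\section{Preliminaries}

\subsection{Notations}
We write $X=\Gamma\backslash\mathbb H^2$ with $\Gamma\subset G={\rm PSL}_2(\R)$, and identify $S^*X$ with $Y=\Gamma\backslash G$. We fix a left-invariant metric on $G$, and the Haar measure for which $L^2(X)\subset L^2(Y)$ isometrically. Let
\[
\dd_s=\begin{pmatrix}e^{s/2}&0\\0&e^{-s/2}\end{pmatrix},\qquad
\nn(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
\mm(y)=\begin{pmatrix}1&0\\y&1\end{pmatrix}.
\]
The geodesic flow is $\Phi^s(g)=g\dd_s$. For $1+xy>0$ we have
\begin{equation}\label{rel}
\begin{gathered}
\nn(x)\dd_s=\dd_s\nn(e^{-s}x),\qquad \mm(y)\dd_s=\dd_s\mm(e^sy),\\
\nn(x)\mm(y)=\mm\Big(\frac y{1+xy}\Big)\,\dd_{2\log(1+xy)}\,\nn\Big(\frac x{1+xy}\Big).
\end{gathered}
\end{equation}
In the coordinates $\mm(y)\dd_s\nn(x)$, the Haar measure is a multiple of $e^s\,dy\,ds\,dx$.

The cusps have disjoint neighbourhoods $(0,\infty)_r\times(\R/\Z)_\theta$, with metric $dr^2+e^{-2r}d\theta^2$. The height $\hgt$ equals $e^r$ there and $1$ elsewhere. For each cusp choose $g_i\in G$ such that its stabilizer is $g_i\nn(\Z)g_i^{-1}$. The \emph{cusp vectors} of $g\in G$ are the row vectors $v=(0,1)g_i^{-1}\gamma g$, $\gamma\in\Gamma$, taken up to sign. Then
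\[
\hgt(\Phi^sg)=\max\Big(1,\ \max_v\,(e^sv_1^2+e^{-s}v_2^2)^{-1}\Big).
\]
Thus $\log\hgt$ is $1$-Lipschitz along geodesics, and concave on each interval where it is positive. The stabilizer of $v$ in $g^{-1}\Gamma g$ consists of the matrices $I+kv^\perp v$, $k\in\Z$, where $v^\perp$ is the column $(v_2,-v_1)$. Every parabolic element of $g^{-1}\Gamma g$ has this form. Disjointness of the horoballs means that $|\det(v,w)|\ge1$ for distinct cusp vectors. Consequently,
\begin{equation}\label{rect}
\text{a rectangle of area $A$ centred at $0$ contains $O(1+A)$ cusp vectors.}
\end{equation}
Indeed, once the rectangle is mapped to a square by an element of ${\rm SL}_2(\R)$, the directions of these vectors are $\gtrsim A^{-1}$ apart.

\subsection{The pseudo-Laplacian and its modes}\label{pseudo}
Fix $c>0$. The operator $\Delta_c$ is associated with the Dirichlet form, restricted to the functions whose zeroth Fourier coefficient in $\theta$ vanishes for $r\ge c$ in each cusp.

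\begin{defi}
Let $E$ be a smooth solution of $\Delta E=(\frac14+t^2)E$, $t>0$. Its truncation $u$ is obtained by removing the zeroth Fourier coefficient on $\{r>c\}$. We call $E$ a \emph{mode} of frequency $t$ if $\|u\|_{L^2}=1$. A family of modes is \emph{admissible} if, for each integer $n$, the truncations of those with frequency in $[n,n+1)$ form a finite orthonormal family.
\end{defi}

By \cite{CdV1} (see also \cite[Sections 1.2 and 2.1]{St}), $\Delta_c$ has discrete spectrum and its eigenfunctions with eigenvalue $>\frac14$ are truncations of modes. So the family in Theorem \ref{main} is admissible.

We use a standard quantization $\Op_h$ with compactly supported kernels, as in \cite{St,Zw}. A semiclassical measure of a sequence of modes is a subsequential limit of $a\mapsto\langle\Op_{h_j}(a)u_j,u_j\rangle$, $a\in C_c^\infty(T^*X)$. In the $i$-th cusp, the zeroth coefficient of $E$ is $e^{r/2}(\alpha_i^+e^{itr}+\alpha_i^-e^{-itr})$. We write $|\alpha|^2=\sum_{i,\pm}|\alpha_i^\pm|^2$, and $|\alpha_j|$ for the mode $E_j$.

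\begin{lem}\label{modes}
The following hold at large frequencies.
\begin{enumerate}
\item In an admissible family, $\sum_{n\le\lambda_j<n+1}|\alpha_j|^2\le C$.
\item The mass of $u$ in $\{\hgt\ge t\}$ is at most $e^{-2t}$.
\item If $\lambda_j\to\infty$ and $|\alpha_j|\to0$, the semiclassical measures belong to $\cM$, and the convergence extends to symbols in $S^0$ that are compactly supported in space.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\chi\ge0$ be a nonzero smooth function supported in a short subinterval of $(0,c)$. The inner product of $u_j$ with the function $e^{r/2}\chi(r)e^{\pm inr}$ on the $i$-th cusp has modulus at least $C^{-1}|\alpha^\pm_{j,i}|-C|\alpha_j|/n$. Bessel's inequality gives (1).

A nonzero Fourier coefficient $e^{r/2}\phi(r)$ of $E$ satisfies $\phi''=((2\pi k)^2e^{2r}-t^2)\phi$. Hence $(|\phi|^2)''\ge6t^2|\phi|^2$ for $e^r\ge t/\pi$. As $|\phi|^2$ is integrable, $|\phi(r+1)|^2\le e^{-2t}|\phi(r)|^2$ there, which gives (2).

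In (3), $u_j-E_j\to0$ in $L^2_{\rm loc}$. So the usual ellipticity and invariance theorems \cite[Chapter 5]{Zw} apply.
\end{proof}

\subsection{Review of entropy}
With the vague topology, $\cM$ is compact, convex and metrizable. We use three known facts, all classical when $X$ is compact.
\begin{itemize}
\item The function $H$ is affine and upper semicontinuous on $\cM$. Semicontinuity is \cite[Theorem A]{EKP} or \cite[Theorem 1.1]{RV}. It is stated there for sequences of probability measures, and the general case follows by normalizing.
\item The measure $\mu_L$ is the unique invariant probability measure of maximal entropy, equal to $1$ \cite{OP}.
\item For a bounded Lipschitz function $a$ on $Y$ and $o\in\mathbb H^2$, the exponential growth rate in $L$ of $\sum_{L-1<d(o,\gamma o)\le L}\exp\int_o^{\gamma o}a$ is the supremum of $h_{\rm KS}(\nu)+\int a\,d\nu$ over invariant probability measures \cite[Theorem 6.1]{PPS}. The integral is taken along the geodesic.
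\end{itemize}

\begin{defi}
A \emph{$\delta$-test function} is a function $a=\frac12+a_0$, where $a_0\in C_c^\infty(Y;\R)$ is a trigonometric polynomial of bounded degree in the fibres, such that $\frac12+\int a_0\,d\nu\le1-H(\nu)+\delta$ for all $\nu\in\cM$.
\end{defi}

We extend $a_0$ to an element of $C_c^\infty(T^*X)$. By the third fact,
\begin{equation}\label{poinc}
\sum_{d(o,\gamma o)\le L}\exp\int_o^{\gamma o}a\le Ce^{(1+2\delta)L}.
\end{equation}

\begin{lem}\label{dual}
For $\mu\in\cM$ and $\delta>0$, there is a $\delta$-test function with $\frac12+\int a_0\,d\mu>1-H(\mu)-\delta$.
\end{lem}

\begin{proof}
By the Hahn--Banach theorem there are $\beta\in\R$ and $a'\in C_c(Y)$ such that $\beta+\int a'd\nu\le1-H(\nu)$ on $\cM$, with equality up to $\delta/2$ at $\mu$. Taking $\nu=0$ gives $\beta\le\frac12$. Let $\chi_n\in C_c(Y;[0,1])$ increase to $1$, and put $a_n=a'-(\frac12-\beta)\chi_n$. Then $\frac12+\int a_n\,d\nu\ge\beta+\int a'd\nu$, and the left side decreases to
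\[
\beta|\nu|+\int a'd\nu+\tfrac12(1-|\nu|)\le1-H(\nu).
\]
The last inequality follows from the one for $\nu/|\nu|$. By semicontinuity and compactness, $\frac12+\int a_n\,d\nu\le1-H(\nu)+\delta/2$ on all of $\cM$ for large $n$. It remains to approximate $a_n$ uniformly.
\end{proof}

\subsection{The counting estimate}
The three theorems will follow from the next statement.

\begin{prop}\label{goal}
There is an absolute constant $C_0$ with the following property. Let $0<\rho<\frac12$, let $\delta>0$ be small, and let $a$ be a $\delta$-test function. Call a mode of frequency $t$ \emph{deviant} if
\[
\tfrac12+\re\langle\Op_{1/t}(a_0)u,u\rangle\ge\rho+\delta\qquad\text{or}\qquad|\alpha|\ge\delta .
\]
For large $\lambda$, an admissible family has at most $\lambda^{(1-\rho)(2-\rho)+C_0\delta}$ deviant modes with frequency in $[\lambda,\lambda+\lambda/\log\lambda]$.
\end{prop}

We fix $\rho,\delta,a$ until this is proved. We shall then choose a large integer $K$, next a small $\eps$ with $1/\eps\in\N$, and finally let $\lambda\to\infty$. We set
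\[
D=\rho(3-\rho),\quad h=\lambda^{-1},\quad\Lambda=(1+\delta)\log\lambda,\quad\ell=\eps\Lambda,\quad S=e^\ell,\quad N=K/\eps .
\]
Note that $(1-\rho)(2-\rho)=2-D$. Constants $C$ are independent of $\lambda$. The constant in $O(\delta)$ is always absolute, once $\eps$ is small and $\lambda$ is large. In particular $\lambda^{O(\delta)}$ absorbs constants, logarithms and absolute powers of $S$.

Let $b=\Lambda^{-1}\log\hgt$. For a function $\phi$ on $Y$ we write $\phi_g(s)=\phi(\Phi^{s\Lambda}g)$. The \emph{cost} of the trajectory of $g$ on $[s,s']$ is
\[
\cost_g(s,s')=\int_s^{s'}a_g+\frac{b_g(s)+b_g(s')}2 .
\]

\section{Estimates on geodesics}\label{geod}

This section contains step 1. No eigenfunction appears in it.

\subsection{Volume of costly trajectories}

\begin{prop}\label{volume}
Let $0\le s'-s\le4$ and $|\beta|\le10$. The set of $g\in Y$ with $b_g(s),b_g(s')\le5$ and $\cost_g(s,s')\ge\beta$ has volume at most $\lambda^{-\beta+O(\delta)}$.
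\end{prop}

\begin{proof}
We may take $s=0$. Let $T=s'\Lambda$. At the price of a factor $O(\Lambda^2)$, we restrict to the subset $\Omega$ where the integer parts $i,i'$ of $\log\hgt(g)$ and $\log\hgt(\Phi^Tg)$ are given.

For $|x|,|y|\le1$ let $g'=g\nn(x)\mm(e^{-T}y)$. For $0\le\sigma\le T$, the distance between $\Phi^\sigma g$ and $\Phi^\sigma g'$ is $O(e^{-\sigma}+e^{\sigma-T})$. So the integrals of $a$ along the two trajectories differ by $O(1)$.

If $i>0$, let $v$ be the shortest cusp vector of $g$, and require $|v_2+xv_1|\ge|v|/10$. If $i'>0$, let $w$ be the shortest cusp vector of $g\dd_T\nn(e^{-T}x)$, and require $|w_1+yw_2|\ge|w|/10$. Each condition excludes an interval of length at most $\frac12$ from $[-1,1]$. So both hold on a set of $(x,y)$ of measure at least $2$.

For such $(x,y)$, the trajectory of $g'$ has height $\asymp e^{i-\sigma}$ at time $-\sigma$ for $0\le\sigma\le i$. It has height $\asymp e^{i'-\sigma}$ at time $T+\sigma$ for $0\le\sigma\le i'$. Since $a=\frac12$ outside a compact set, $g'$ belongs to the set $\Omega'$ defined by
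\[
\hgt(\Phi^{-i}g'),\ \hgt(\Phi^{T+i'}g')\le C,\qquad\int_{-i}^{T+i'}a(\Phi^\sigma g')\,d\sigma\ge\beta\Lambda-C .
\]
Right translations preserve volume, so Fubini's theorem gives $\vol\Omega\le2\vol\Omega'$.

Let $L=T+i+i'\le14\Lambda$. A trajectory from $\Omega'$ lifts to a segment whose ends are within $O(1)$ of $o$ and of some $\gamma o$. Then $d(o,\gamma o)=L+O(1)$ and $\int_o^{\gamma o}a\ge\beta\Lambda-C$. Each $\gamma$ accounts for a volume $O(e^{-L})$. By \eqref{poinc}, $\vol\Omega'\le Ce^{-\beta\Lambda+2\delta L}$.
\end{proof}

\subsection{Pairs of geodesics with the same length}
Let $R\ge2$ and let $\zeta>0$ be small. For $q\in G$, let $\cN(q)$ be the number of $A\in q^{-1}\Gamma q$ which, for one choice of sign, satisfy
\begin{equation}\label{coll}
|A_{11}-1|\le\zeta,\qquad|A_{12}|\le1,\qquad|A_{21}|\le R .
\end{equation}
This is a function on $Y$. We write $\cN=\cN_0+\cN_1$, where $\cN_1$ counts the hyperbolic elements.

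\begin{prop}\label{pairs}
Uniformly in $q$, $R$ and $\zeta$,
\begin{gather}
\cN_0(q)\le C\log R\,\Big(1+\zeta\max_{-\log(R/\zeta)\le s\le\log(1/\zeta)}\hgt(\Phi^sq)\Big),\label{N0}\\
\int_{-1}^1\cN_1(q\mm(y))\,dy\le C\zeta R\log R.\label{N1}
\end{gather}
\end{prop}

It is essential that \eqref{N1} does not deteriorate when $q$ is high in a cusp. This comes from the next lemma.

\begin{lem}\label{rows}
For $R\ge1$, the number of hyperbolic $A\in q^{-1}\Gamma q$ whose first row is $O(1)$ and whose second row is $O(R)$ is $O(R)$, uniformly in $q$.
\end{lem}

\begin{proof}
Suppose $\hgt(q)=1$. For a fixed small neighbourhood $\mathcal O$ of the identity, the sets $A\mathcal O$ are disjoint, and their elements satisfy bounds of the same form. Parametrize a matrix by its first row $w$ and the component $yw$ of its second row along $w$. The Haar measure is a multiple of $dy\,dw$. So the volume available is $O(\int_{|w|\le C}R|w|^{-1}dw)=O(R)$.

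Otherwise, $q$ has a cusp vector $v$ with $|v|<1$. Put $\|w\|=\max(|w_1|/R,|w_2|)$. The columns of $A^{-1}$ are $O(R)$ and $O(1)$, so the cusp vector $w=vA^{-1}$ satisfies $\|w\|\le C|v|$. As $A$ is hyperbolic, $w\ne\pm v$, and $|\det(v,w)|\ge1$ gives $\|w\|\ge(2R|v|)^{-1}$.

The other elements with the same $w$ have inverses $A^{-1}+kv^\perp w$. The bounds on the columns force $|k|\le C(|v|\,\|w\|)^{-1}$, a quantity which is bounded below. By \eqref{rect} there are $O(1+R\kappa^2)$ cusp vectors with $\|w\|\le\kappa$. Summing over dyadic $\kappa$ between $(2R|v|)^{-1}$ and $C|v|$, we obtain
\[
\sum_\kappa\frac{1+R\kappa^2}{|v|\kappa}=O(R).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{pairs}]
If $I+kv^\perp v$ is counted and $k\neq0$, then $|k|v_2^2\le1$, $|k|v_1^2\le R$, and $kv_1v_2$ is within $\zeta$ of $0$ or $-2$. Thus $|v_2|\le1$, $|v_1|\le\sqrt R$ and $|v_1v_2|\le3$. This region is covered by $O(\log R)$ centred rectangles of bounded area, so there are $O(\log R)$ possible $v$. For each of them, the number of $k$ is at most
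\[
C\min\big(1+\zeta|v_1v_2|^{-1},\ v_2^{-2},\ Rv_1^{-2}\big).
\]
Let $s$ be the point of $[-\log(R/\zeta),\log(1/\zeta)]$ closest to $\log|v_2/v_1|$. According as $s$ is interior, the right end or the left end, $2\hgt(\Phi^sq)$ is at least $|v_1v_2|^{-1}$, $(\zeta v_2^2)^{-1}$ or $R(\zeta v_1^2)^{-1}$. This proves \eqref{N0}.

Let now $A\in q^{-1}\Gamma q$ be hyperbolic. Replacing $q$ by $q\mm(y)$ replaces $A$ by $B=\mm(-y)A\mm(y)$, and
\[
B_{12}=A_{12},\qquad B_{11}=A_{11}+yA_{12}.
\]
Hence $A$ is counted for a set of $y$ of measure at most $4\zeta/|A_{12}|$.

Suppose that it is counted for some $y$. Since $B_{22}=(1+B_{12}B_{21})/B_{11}$, its trace is $2+O(\zeta^2+R|A_{12}|)$. Closed geodesics have length bounded below, so $|A_{12}|\ge(CR)^{-1}$. If $\kappa/2<|A_{12}|\le\kappa$, then $B_{22}=O(\kappa R)$, and returning to $A$ we find
\[
A_{11}=O(1),\quad A_{12}=O(\kappa),\quad A_{21}=O(R),\quad A_{22}=O(\kappa R).
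\]
After conjugation by a diagonal matrix depending only on $\kappa$, the rows are $O(1)$ and $O(\kappa R)$. By Lemma \ref{rows} there are $O(\kappa R)$ such elements, and they contribute $O(\zeta R)$. Summing over dyadic $\kappa$ gives \eqref{N1}.
\end{proof}

\section{A propagator on the cosphere bundle}

In this section we lift functions from $X$ to $Y$, where observables become multiplication operators and the wave group becomes a convolution. Describing wave propagation by the classical flow and a projection on wave packets is an idea of Faure--Tsujii \cite{FT}.

\subsection{The microlocal lift}
Let $Q=\sqrt{(\Delta-1/4)_+}$, and let $U$ be the action of $G$ on $L^2(Y)$ by right translation. We say that $w\in L^2(X)$ is \emph{localized at $t$} if its spectral support for $Q$ is in $[t-2,t+2]$. Here always $t\in[\lambda,\lambda+\lambda/\log\lambda]$.

The principal series $\pi_t$ acts by right translation on the even functions $\phi$ of a row vector which are homogeneous of degree $-1+2it$. It has the orthonormal basis $e_k(\cos\theta,\sin\theta)=e^{2ik\theta}$. We identify it unitarily with $L^2(\R_z)$ by $\phi\mapsto\pi^{-1/2}h^{1/4}\phi(1,\sqrt h\,z)$, and we let
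\[
\psi(z)=(2/\pi)^{1/4}e^{-z^2}.
\]
The representation generated by the range of $\one_{(0,\infty)}(Q)$ is a direct integral of copies of the $\pi_t$, in which functions on $X$ correspond to $e_0$. For $w$ in this range, replacing $e_0$ by $e_k$ defines $w^{(k)}\in L^2(Y)$, and replacing it by $\psi$ defines $Vw\in L^2(Y)$. The map $V$ is an isometry. It is a version of the lift of \cite{Ze1,Wo,Li1}, and we recall the usual argument.

\begin{lem}\label{lift}
Uniformly for $w$ localized at $t$,
\[
\langle a_0Vw,Vw\rangle=\langle\Op_{1/t}(a_0)w,w\rangle+o(\|w\|^2),\qquad
\langle\phi Vw,Vw\rangle=\langle\phi w,w\rangle+o(\|w\|^2),
\]
where $\phi$ is any function on $X$ that is bounded in $C^1$.
\end{lem}

\begin{proof}
As a function on the circle, $\psi$ is within $o(1)$ in $L^2$ of $h^{-1/4}\psi_1(\theta/\sqrt h)$, where $\psi_1(z)=\sqrt\pi e^{-iz^2}\psi(z)$. Thus $Vw=\sum c_kw^{(k)}+o(\|w\|)$, with a sum over $|k|\le\lambda^{3/4}$, where $\sum|c_k|^2\to1$ and $\sum|c_{k+1}-c_k|^2\to0$.

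The raising and lowering operators are left-invariant vector fields $\partial_\pm$ with $\partial_+^*=-\partial_-$ and $\partial_\pm e_k=(it-\frac12\mp k)e_{k\pm1}$. Let $\phi$ be bounded in $C^1(Y)$ and of pure degree $m$ in the fibres. An integration by parts gives
\[
(it-\tfrac12-k)\langle\phi w^{(k+1)},w^{(k+m+1)}\rangle=(it-\tfrac12-k-m)\langle\phi w^{(k)},w^{(k+m)}\rangle+O(\|w\|^2).
\]
So $\langle\phi w^{(k)},w^{(k+m)}\rangle$ changes by $O(h\|w\|^2)$ at each step in $k$. Therefore
\[
\langle\phi Vw,Vw\rangle=\langle\phi w,w^{(m)}\rangle+o(\|w\|^2).
\]
The case $m=0$ is the second claim. In general $w^{(m)}=(\partial_\pm/it)^{|m|}w+o(\|w\|)$. After integration over the fibres, $\langle\phi w,w^{(m)}\rangle$ thus becomes the matrix element of a semiclassical differential operator whose principal symbol on $S^*X$ is $\phi$. This gives the first claim.
\end{proof}

\subsection{Propagation and Egorov theorem}
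Choose a Schwartz function $\vartheta$ such that $\hat\vartheta(\tau)=\int\vartheta(\sigma)e^{i\tau\sigma}d\sigma$ is supported in $[\frac12,2]$, with $0\le\hat\vartheta(\tau)\le\sqrt\tau$ there and $\hat\vartheta(1)=1$. Put $\cK(y,\sigma,x)=\frac{\sqrt2}{\pi}e^{-y^2}\vartheta(\sigma)e^{-x^2}$ and
\[
P_s=e^{s/2}\int_{[-S,S]^3}\cK(y,\sigma,x)\,U\big(\mm(\sqrt h\,y)\,\dd_{s+h\sigma}\,\nn(\sqrt h\,x)\big)\,dy\,d\sigma\,dx,\qquad P=P_\ell .
\]

\begin{prop}\label{prop}
Uniformly for $\sqrt\ell\le s\le\ell$, for localized $w$, and for bounded Lipschitz functions $\phi$ on $Y$,
\begin{gather}
\|P_s\|\le1+o(1),\qquad P_sVw=Ve^{isQ}w+o(\|w\|),\label{contr}\\
\|P_s\phi-(\phi\circ\Phi^s)P_s\|\le CS^3\sqrt h\,{\rm Lip}(\phi).\label{egorov}
\end{gather}
\end{prop}

\begin{proof}
The estimates \eqref{contr} are proved in the appendix. For \eqref{egorov}, the measure defining $P_s$ has total variation $O(S^{1/2})$. By \eqref{rel}, it moves $g$ to points within $O(S^2\sqrt h)$ of $\Phi^sg$.
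\end{proof}

\section{Hilbert--Schmidt bound}

We now carry out step 2. The main result of this section is Proposition \ref{HS}.

\subsection{Long products}

\begin{lem}\label{kernel}
Fix $p\ge2$, and let $W=\phi_0P\phi_1\cdots P\phi_p$, where the $\phi_k$ are bounded functions. Let $\Omega$ be the set of $g$ such that $\Phi^{k\ell}g$ is within $CS\sqrt h$ of $\supp\phi_k$ for every $k$. Then
\[
\|W\|_{\rm HS}^2\le C\lambda^2S^4\int_\Omega\cN'(g)\,dg,
\]
where $\cN'(g)$ is the number of $A\in g^{-1}\Gamma g$ with
\[
|A_{11}-1|\le CS^2h,\qquad|A_{12}|\le Ce^{p\ell}S\sqrt h,\qquad|A_{21}|\le CS\sqrt h .
\]
\end{lem}

\begin{proof}
Consider $p$ elements $\mm(y_k)\dd_{\ell+\sigma_k}\nn(x_k)$ with $|y_k|,|x_k|\le S\sqrt h$ and $|\sigma_k|\le Sh$. By \eqref{rel} and induction, their product belongs to
\[
\mathcal B=\{\mm(y)\dd_{p\ell+\sigma}\nn(x):\ |y|,|x|\le2S\sqrt h,\ |\sigma|\le CS^2h\},
\]
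and the product of the first $k$ is within $CS\sqrt h$ of $\mm(y)\dd_{k\ell}$. When the other variables are fixed, the map $(y_1,\sigma_1,x_p)\mapsto(y,\sigma,x)$ has the form
\[
(y_1+e^{-\sigma_1}y',\ \sigma_1+\sigma',\ x_p+x'),
\]
so its Jacobian is $1$. The absolute values of the $p$ kernels therefore have a convolution of density at most $C\lambda^2e^{p\ell/2}$ with respect to $dy\,d\sigma\,dx$. With respect to the Haar measure the density is at most $C\lambda^2e^{-p\ell/2}$.

It follows that the kernel of $W$ on $Y\times Y$ is bounded by $C\lambda^2e^{-p\ell/2}\,n(g,g')$. Here $n(g,g')$ counts the $\gamma\in\Gamma$ such that $g^{-1}\gamma g'=\mm(y)\dd_{p\ell+\sigma}\nn(x)\in\mathcal B$ and $g\mm(y)\in\Omega$. Unfolding one of the two factors,
\[
\iint n^2\le\int_Y\int_{\mathcal B}\one_\Omega(g\mm(y))\,|\{\gamma:\ g^{-1}\gamma gB\in\mathcal B\}|\,dB\,dg,
\]
where $B=\mm(y)\dd_{p\ell+\sigma}\nn(x)$. Put $g_0=g\mm(y)$. If $g^{-1}\gamma gB$ has coordinates $(y',\sigma',x')$ in $\mathcal B$, then
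\[
g_0^{-1}\gamma g_0=\mm(y'-y)\,\dd_{\sigma'-\sigma}\,\nn\big(e^{p\ell+\sigma}(x'-x)\big).
\]
This element is counted by $\cN'(g_0)$. Since $\vol\mathcal B\le Ce^{p\ell}S^4h^2$, the lemma follows.
\end{proof}

\subsection{Words and regular trajectories}
Let $\omega:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1-\delta/2]$ and to $0$ on $[1,\infty)$. We set
\[
f=(a-\rho)\,\omega(b),\qquad\langle\phi\rangle=\frac1\ell\int_0^\ell\phi\circ\Phi^s\,ds,\qquad\Theta=\big(\langle a\rangle,\langle f\rangle,\min(b,10)\big).
\]
The map $\Theta$ sends $Y$ to a fixed bounded subset of $\R^3$, and it is $CS$-Lipschitz. Fix a finite smooth partition of unity $(\chi_i)$ on this subset, with supports of diameter at most $\eps$.

A \emph{word} is a sequence $\mathbf i=(i_0,\dots,i_N)$. The number of words does not depend on $\lambda$. A point $g$ \emph{follows} $\mathbf i$ at the index $k$ if $\Theta(\Phi^{k\ell}g)$ is within $\eps$ of $\supp\chi_{i_k}$. It follows $\mathbf i$ if it does so at every index.

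\begin{defi}\label{regular}
A point $g$ is \emph{regular} if, for each $s\in[0,K-3]$ with $b_g(s)\le1$, at least one of the following holds.
\begin{enumerate}
\item[(A)] Every subinterval of $[s,s+3-\rho]$ has cost at most $D+(b^*-1)_+$, where $b^*$ is the maximum of $b_g$ on $[s,s+3-\rho]$.
\item[(B)] Every subinterval of $[s,s+2-\rho]$ has cost at most $D-\rho$.
\end{enumerate}
Subintervals reduced to a point are allowed.
\end{defi}

\begin{prop}\label{HS}
Suppose that no regular point follows $\mathbf i$. Let $\phi_0,\dots,\phi_N$ be bounded and $CS$-Lipschitz, with $\phi_k$ supported in $\Theta^{-1}(\supp\chi_{i_k})$. Then, in operator norm,
\[
\phi_0P\phi_1\cdots P\phi_N=W'+o(1),\qquad\text{where }\ \|W'\|_{\rm HS}^2\le\lambda^{2-D+O(\delta)} .
\]
\end{prop}

\begin{proof}
If no point follows $\mathbf i$, the product vanishes by Lemma \ref{kernel}. Otherwise some point follows $\mathbf i$ and violates both (A) and (B) at some $s$. Let $b^*\le4$ be its maximum as in (A), and let $I_A\subset[s,s+3-\rho]$ and $I_B\subset[s,s+2-\rho]$ be intervals where the two conditions fail.

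Put $k_0=\lfloor s/\eps\rfloor$ and $k_1=\lceil(s+3-\rho)/\eps\rceil$. Let $\Omega_*$ be the set of points that follow $\mathbf i$ at the indices $k_0,\dots,k_1$. For two such points, the functions $b_g$ and the costs differ by $O_a(\eps)$ on $[s,s+3-\rho]$. So for small $\eps$, every $g\in\Omega_*$ satisfies $b_g\le b^*+\delta$ on this interval, and
\begin{equation}\label{costs}
\cost_g(I_A)\ge D+(b^*-1)_+-\delta,\qquad\cost_g(I_B)\ge D-\rho-\delta .
\end{equation}

We first shorten the product at both ends of this range. Let $n_0$ be the largest integer with $S^{n_0+5}\le\sqrt\lambda$, so that $\eps n_0=\frac12+O(\delta)$. We apply \eqref{egorov} $n_0$ times at each end, to functions that are $CS^{n_0+1}$-Lipschitz. This gives
\[
\phi_{k_0}P\cdots P\phi_{k_1}=P^{n_0}WP^{n_0}+O(S^{-1}),\qquad W=\phi'P\phi_{k_0+n_0+1}\cdots\phi_{k_1-n_0-1}P\phi'',
\]
where
\[
\phi'=\prod_{k=0}^{n_0}\phi_{k_0+n_0-k}\circ\Phi^{-k\ell},\qquad\phi''=\prod_{k=0}^{n_0}\phi_{k_1-n_0+k}\circ\Phi^{k\ell}.
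\]
All the other factors are bounded, so it suffices to estimate $\|W\|_{\rm HS}$.

We apply Lemma \ref{kernel}, with $p\ell=(2-\rho+O(\delta))\log\lambda$. Since $S^{n_0+2}\sqrt h\to0$, its set $\Omega$ is contained in $\Phi^{(k_0+n_0)\ell}\Omega_*$. The matrices counted by $\cN'$ have $|A_{12}|\le\lambda^{3/2-\rho+O(\delta)}$ and $|A_{21}|\le\lambda^{-1/2+O(\delta)}$. Moving the base point by $\Phi^\sigma$ divides $A_{12}$ by $e^\sigma$, multiplies $A_{21}$ by $e^\sigma$, and preserves $A_{11}$. We move it from the time $(k_0+n_0)\ell=(s+\frac12+O(\delta))\Lambda$ to the time $T=(s+2-\rho+C'\delta)\Lambda$, with $C'$ a large absolute constant. We obtain
\[
\|W\|_{\rm HS}^2\le\lambda^{2+O(\delta)}\int_{\Omega_1}(\cN_0+\cN_1),\qquad\Omega_1=\Phi^T\Omega_*,
\]
where the parameters in \eqref{coll} are $\zeta=\lambda^{-1+O(\delta)}$ and $R=\lambda^{1-\rho+O(\delta)}$.

In units of $\Lambda$, the times that occur in \eqref{N0} form the interval $[s,s+3-\rho]$, up to $O(\delta)$. Hence $\cN_0\le\lambda^{(b^*-1)_++O(\delta)}$ on $\Omega_1$. Proposition \ref{volume}, applied to $I_A$, gives $\int_{\Omega_1}\cN_0\le\lambda^{-D+O(\delta)}$.

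Let $\Omega_2=\Omega_1\mm([-1,1])$. The backward trajectories of $q$ and $q\mm(y)$ converge exponentially, and $I_B$ ends before the time $T$. So the second bound in \eqref{costs} holds on $\Phi^{-T}\Omega_2$ with $2\delta$ in place of $\delta$. By Proposition \ref{volume}, $\vol\Omega_2\le\lambda^{-D+\rho+O(\delta)}$. Then \eqref{N1} gives
\[
2\int_{\Omega_1}\cN_1=\int_{\Omega_2}\int_{-1}^1(\one_{\Omega_1}\cN_1)(q\mm(y))\,dy\,dq\le\lambda^{-\rho+O(\delta)}\vol\Omega_2\le\lambda^{-D+O(\delta)}.\qedhere
\]
\end{proof}

\section{Analysis far in the cusp}\label{cusp}

We prove two opposite bounds on the function $f$. Its integral along a regular trajectory is bounded above independently of $K$, whereas its mean in a deviant mode is positive. In this section, constants do not depend on $K$ or $\eps$.

\subsection{Regular trajectories}

\begin{prop}\label{greedy}
Let $C_1=1+3\sup|a-\rho|$. If $g$ is regular, then
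\[
\int_0^Kf_g\le C_1\big(\one_{b_g(0)\le1}+\one_{b_g(K)\le4}\big).
\]
\end{prop}

\begin{proof}
We drop the index $g$. For large $\lambda$ we have $a=\frac12>\rho$ wherever $\omega(b)<1$, so $f\le a-\rho$ everywhere. Call \emph{return} the right end of a component of $\{b>1\}$.

We advance by steps. We start at $0$ if $b(0)\le1$, and otherwise at the first return, before which $f$ vanishes. From $s\le K-3$ with $b(s)\le1$, we go to a time $s^+$ chosen as follows.

(i) If (B) holds, let $s^+=s+2-\rho$. Then $b(s^+)=\cost(s^+,s^+)<1$. As $D-\rho=\rho(2-\rho)$, we have $\int_s^{s^+}f\le-b(s)/2$.

(ii) If only (A) holds and $b^*\le1$, let $s^+=s+3-\rho$. As $D=\rho(3-\rho)$, we have again $\int_s^{s^+}f\le-b(s)/2$.

(iii) If only (A) holds and $b^*>1$, let $s''$ be a point where $b^*$ is attained. Let $(s',s^+)$ be the component of $\{b>1\}$ containing it; possibly $s^+=\infty$. There $a=\frac12$ and $f=0$. Since $s''-s'\ge b^*-1$, we have $\cost(s,s'')\ge\cost(s,s')+b^*-1$. So (A) gives $\cost(s,s')\le D$, and
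\[
\int_s^{s^+}f\le D-\frac{b(s)+1}2-\rho(s'-s).
\]
As $s'-s\ge1-b(s)$, this is at most $D-\rho-\frac12\le\frac14$. If $s$ is a return, concavity forces $b$ to go down to $0$ before it rises again. In that case $s'-s\ge2$, and the bound improves to $D-1-2\rho\le-\frac34$.

Cut the sequence of steps after each step of type (iii). A group that begins at a return has total at most $0$: its first step contributes at most $-\frac12$, and only its last step can be positive, by at most $\frac14$. The only other possible group is the first one, when $b(0)\le1$, and its total is at most $\frac14$.

We stop at the first $s>K-3$. If $s>K$, then $f$ vanishes on $[K,s)$ and we are done. Otherwise $b(K)\le4$ and $\int_s^Kf\le3\sup|a-\rho|$.
\end{proof}

\subsection{From modes to quasimodes}
Let $(E_j)_{j\in J}$ be deviant modes of an admissible family, with frequencies in $[\lambda,\lambda+\lambda/\log\lambda]$. We put $M=K^4$ and truncate them much higher:
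\[
\tilde u_j=u_j+\chi(b/M)(E_j-u_j),
\]
where $\chi$ is a smooth cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $n\le\lambda_j<n+1$ we set
\[
w_j=\one_{[n-1,n+2]}(Q)\tilde u_j,\qquad v_j=Vw_j,\qquad\fm_j=1+|\alpha_j|^2\Lambda .
\]

\begin{lem}\label{quasi}
There is $c_1>0$ such that, for large $\lambda$:
\begin{enumerate}
\item $\frac12\le\|v_j\|^2\le CM\fm_j$ and $\|\one_{b\le7}\,v_j\|^2\le C\fm_j$;
\item $\sum_j\|Wv_j\|^2\le CM\Lambda\|W\|_{\rm HS}^2$ for every operator $W$ on $L^2(Y)$;
\item $\|Ve^{isQ}w_j-e^{is\lambda_j}v_j\|\le CK^{-1}\sqrt{\fm_j}$ for $|s|\le K\Lambda$;
\item $\langle fv_j,v_j\rangle\ge c_1\fm_j$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $(\Delta-\frac14-\lambda_j^2)\tilde u_j$ is the commutator $[\Delta,\chi(b/M)]$ applied to the zeroth coefficient of $E_j$. Its norm is at most $C\lambda_j|\alpha_j|(M\Lambda)^{-1/2}$. Hence
\[
\|(Q-\lambda_j)\tilde u_j\|\le C|\alpha_j|(M\Lambda)^{-1/2}.
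\]
This gives (3). It also gives $\|w_j-\tilde u_j\|=o(1)$, since $|\alpha_j|\le C$. The bounds in (1) are clear for $\tilde u_j$, and Lemma \ref{lift} transfers them to $v_j$.

Fix $n$. The $u_j$ with $n\le\lambda_j<n+1$ are orthonormal, and for these indices $\sum\|\tilde u_j-u_j\|^2\le CM\Lambda$ by Lemma \ref{modes}. So for $\phi\in L^2(X)$,
\[
\sum_{n\le\lambda_j<n+1}|\langle\phi,w_j\rangle|^2\le CM\Lambda\,\|\one_{[n-1,n+2]}(Q)\phi\|^2 .
\]
Summing over $n$ gives $\sum_j|\langle\phi,w_j\rangle|^2\le CM\Lambda\|\phi\|^2$, which implies (2).

For (4), write $f=a_0+(\frac12-\rho)\omega(b)$. On a fixed compact set, $\tilde u_j-u_j$ has norm $O(|\alpha_j|)=o(\sqrt{\fm_j})$. By Lemma \ref{modes}, $\langle\omega(b)u_j,u_j\rangle\to1$. The function $\tilde u_j-u_j$ is orthogonal to $\omega(b)u_j$, and its mass in $\{\omega(b)=1\}$ is at least $|\alpha_j|^2\Lambda/2$. Lemma \ref{lift} now gives
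\[
\langle fv_j,v_j\rangle\ge\Big(\tfrac12+\re\langle\Op_{h_j}(a_0)u_j,u_j\rangle-\rho\Big)+\tfrac12\big(\tfrac12-\rho\big)|\alpha_j|^2\Lambda-o(\fm_j).
\]
The first term is bounded. For a deviant mode, either it is at least $\delta$, or $|\alpha_j|^2\Lambda\ge\delta^2\Lambda\to\infty$. In both cases (4) follows.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Proposition \ref{goal}]
Suppose that $|J|\ge\lambda^{2-D+C_0\delta}$ along a sequence $\lambda\to\infty$, where $C_0$ exceeds the constant of Proposition \ref{HS} by $1$.

Let $\omega_1:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,5]$ and to $0$ on $[6,\infty)$. Define real functions on $Y$ by
\[
F_0=\eps\langle f\rangle-C_1\omega_1(b),\qquad F_k=\eps\langle f\rangle\quad(0<k<N),\qquad F_N=-C_1\omega_1(b).
\]
With $Z=\sum_j\|v_j\|^2$, consider the entire function
\[
\Xi_\lambda(z)=\frac1Z\sum_{j\in J}\big\langle e^{zF_0}Pe^{zF_1}\cdots Pe^{zF_N}v_j,\ P^Nv_j\big\rangle .
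\]
These functions are locally bounded, so a subsequence converges locally uniformly to an entire function $\Xi$. By \eqref{contr},
\begin{equation}\label{iter}
P^kv_j=Ve^{ik\ell Q}w_j+o(\|v_j\|),\qquad0\le k\le N .
\end{equation}
Thus $\Xi(0)=1$. Also $|\Xi|\le1$ on the imaginary axis, because $\|P\|\le1+o(1)$.

\emph{Upper bound for $\Xi'(0)$.} Fix $z$ with $\re z\ge0$. We insert $1=\sum_i\chi_i(\Theta)$ next to each exponential, and obtain a sum over words of products with $\phi_k=\chi_{i_k}(\Theta)e^{zF_k}$.

If no regular point follows the word, we use Proposition \ref{HS}, Lemma \ref{quasi}(2) and the Cauchy--Schwarz inequality. The contribution of the word is at most
\[
C\big(M\Lambda\|W'\|_{\rm HS}^2/Z\big)^{1/2}+o(1),
\]
and this tends to $0$ since $Z\ge|J|/2$.

If a regular point $g$ follows the word, Proposition \ref{greedy} gives $\sum_kF_k(\Phi^{k\ell}g)\le0$. Each $F_k$ is a function of $\Theta$, with Lipschitz constant $\eps$ for $0<k<N$ and $O(1)$ for $k=0,N$. Hence $\sum_k\sup_{\supp\phi_k}F_k\le C_2\eps$, where $C_2$ depends on $K$ but not on $\eps$. The product then has norm at most $(1+o(1))e^{C_2\eps\re z}$.

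Therefore $e^{-C_2\eps z}\Xi(z)$ is bounded on the right half-plane by the number of words. By the Phragm\'en--Lindel\"of principle it is bounded by $1$. Since $\Xi(0)=1$,
\begin{equation}\label{upper}
\re\Xi'(0)\le C_2\eps .
\end{equation}

\emph{Lower bound for $\Xi'(0)$.} In this part, constants are independent of $K$ and $\eps$. If $\|B\|\le1+o(1)$ and $\|Bv\|=(1+o(1))\|v\|$, then $B^*Bv=v+o(\|v\|)$. We apply this to $B=P^k$ and $v=P^{N-k}v_j$, and get
\[
Z\,\Xi_\lambda'(0)=\sum_j\sum_{k=0}^N\langle F_kP^{N-k}v_j,P^{N-k}v_j\rangle+o(Z).
\]
Let $\phi$ be bounded and supported in $\{b\le7\}$. By \eqref{contr}, \eqref{iter} and Lemma \ref{quasi}(1),(3),
\begin{equation}\label{inv}
\langle\phi Bv_j,Bv_j\rangle=\langle\phi v_j,v_j\rangle+O(\fm_j/K)
\end{equation}
for $B=P^k$ with $k\le N$, and for $B=P_s$ with $\sqrt\ell\le s\le\ell$. By \eqref{egorov},
\[
\langle(f\circ\Phi^s)P_sv_j,P_sv_j\rangle=\langle fv_j,P_s^*P_sv_j\rangle+o(\fm_j)=\langle fv_j,v_j\rangle+o(\fm_j).
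\]
We combine this with \eqref{inv} and average over $s$; the times $s<\sqrt\ell$ contribute $o(\fm_j)$. This gives $\langle\langle f\rangle v_j,v_j\rangle=\langle fv_j,v_j\rangle+O(\fm_j/K)$. Using \eqref{inv} once more, together with $N\eps=K$ and Lemma \ref{quasi}(1),(4), we find
\[
Z\re\Xi_\lambda'(0)\ge(c_1K-C)\sum_j\fm_j .
\]

Choose $K$ so that $c_1K-C\ge1$. As $Z\le CK^4\sum_j\fm_j$, we obtain $\re\Xi'(0)\ge(CK^4)^{-1}$. For small $\eps$ this contradicts \eqref{upper}.
\end{proof}

We shall use an elementary diagonal argument. Given countably many sets whose counting functions are $o(\lambda^\beta)$, $\beta>0$, there is a set with counting function $o(\lambda^\beta)$ which contains all but finitely many elements of each.

\begin{proof}[Proof of Theorem \ref{main}]
Call a triple $(\rho,\delta,a)$ \emph{allowed} if Proposition \ref{goal} applies to it and $(1-\rho)(2-\rho)+C_0\delta<\eta+\eta^2$. If $1-\eta<\rho<\frac12$, this holds for all small $\delta$. Summing over $O(\log^2\lambda)$ intervals, we see that an admissible family has $o(\lambda^{\eta+\eta^2})$ modes of frequency at most $\lambda$ which are deviant for a given allowed triple.

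Let $\mu\in\cM$ with $H(\mu)<\eta$. Choose $\rho$ with $1-\eta<\rho<\min(\frac12,1-H(\mu))$. By Lemma \ref{dual} there is an allowed triple $(\rho,\delta,a)$ such that the open set
\[
\Big\{\nu\in\cM:\ \tfrac12+\int a_0\,d\nu>\rho+\delta\Big\}
\]
contains $\mu$. Countably many of these sets cover $\{H<\eta\}$. To the corresponding triples we add a sequence of allowed triples with $\delta\to0$, and we call $\mathcal T$ the resulting countable family.

Consider a sequence of modes, with frequencies tending to infinity, in which only finitely many are deviant for each triple of $\mathcal T$. Then $|\alpha_j|\to0$, so its semiclassical measures belong to $\cM$ by Lemma \ref{modes}. They lie in none of the chosen open sets, so they satisfy $H\ge\eta$. It remains to apply the diagonal argument to the sets of deviant indices of the triples of $\mathcal T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{power}]
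The set of $\mu\in\cM$ with $|\int a\,d\mu-\int a\,d\mu_L|\ge\eps$ is compact and does not contain $\mu_L$. By semicontinuity, there is $\eta\in(\frac12,1)$ such that $H<\eta$ on it. Take the set $\cE$ constructed above for this $\eta$. By Lemma \ref{modes}(3), only finitely many $j\notin\cE$ are counted in Theorem \ref{power}. So we may take $\kappa=2-\eta-\eta^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{golden}]
Let $\eta=\frac{\sqrt5-1}2$, so that $\eta+\eta^2=1$, and let $\mathcal T$ be as above. Fix a triple of $\mathcal T$, and choose one deviant mode in each interval $[n,n+1)$ that contains the frequency of one. This family is admissible, so there are $o(\lambda)$ such integers $n\le\lambda$. The diagonal argument gives a set of density zero which, for each triple, contains all but finitely many of these integers. Its complement $\mathcal G$ has the required property.

Finally, $H(\mu)\le\frac12(1+|\mu|)$, and $H(\mu)\le1-p$ if the closed geodesics carry a mass $p$. This gives the last two assertions.
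\end{proof}

\appendix

\section{Norm of the propagator}

We prove \eqref{contr} by comparing $G$, near the identity, with the Heisenberg group. The latter is $\R^3$ with the law
\[
(y,\sigma,x)\cdot(y',\sigma',x')=(y+y',\ \sigma+\sigma'+2xy',\ x+x').
\]
We write $*$ for its convolution and $\phi^*(\xi)=\overline{\phi(\xi^{-1})}$. For $\xi=(y,\sigma,x)$, let
\[
\iota(\xi)=\mm(\sqrt h\,y)\,\dd_{h\sigma}\,\nn(\sqrt h\,x),\qquad U_h(\phi)=\int\phi(\xi)U(\iota(\xi))\,d\xi .
\]
Put $\cK_s(y,\sigma,x)=e^{-s/2}\cK(y,\sigma,e^{-s}x)$. Since $\cK$ is a Schwartz function,
\[
P_s=U_h(\cK_s)U(\dd_s)+O(h^\infty).
\]

By \eqref{rel}, $\iota(\xi)\iota(\xi')=\iota(\xi'')$, where
\[
\xi''=\Big(y+\frac{e^{-h\sigma}y'}{1+hxy'},\ \ \sigma+\sigma'+\frac2h\log(1+hxy'),\ \ x'+\frac{e^{-h\sigma'}x}{1+hxy'}\Big).
\]
For $|\xi|,|\xi'|\le S^5$, this differs from $\xi\cdot\xi'$ by $O(hS^C)$ in $C^1$, with an absolute exponent $C$. The same holds for inverses. We take $\eps$ small enough that all such errors tend to $0$. Suppose that $\phi_1,\phi_2$ and their gradients are $O((1+|\xi|/S)^{-n})$ for every $n$. We discard the region $|\xi|>S^2$, change variables, and compare densities in $L^1$. This gives
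\begin{equation}\label{heis}
U_h(\phi_1)U_h(\phi_2)^*=U_h(\phi_1*\phi_2^*)+O(hS^C),\qquad U_h(\phi_1)^*=U_h(\phi_1^*)+O(hS^C).
\end{equation}

The Heisenberg group acts on $L^2(\R)$ by $\varrho_\tau(\xi)F(z)=e^{i\tau(\sigma+2yz)}F(z+x)$. The operator $\varrho_\tau(\phi)$ has kernel
\[
\iint\phi(y,\sigma,z'-z)\,e^{i\tau(\sigma+2yz)}\,dy\,d\sigma .
\]
If this is a Schwartz function of $(\tau,z,z')$ supported in $\frac12\le\tau\le2$, Fourier inversion bounds $\|\phi\|_{L^1}$ by finitely many of its seminorms. We compute
\begin{equation}\label{schr}
\varrho_\tau(\cK_s)F(z)=\sqrt{2/\pi}\;\hat\vartheta(\tau)\,e^{-\tau^2z^2}\,e^{-s/2}\int\exp(-e^{-2s}x^2)\,F(z+x)\,dx .
\end{equation}
So $\varrho_\tau(\cK_s*\cK_s^*)$ has kernel
\[
\sqrt{2/\pi}\;\hat\vartheta(\tau)^2\,e^{-\tau^2(z^2+z'^2)}\exp\big(-\tfrac12e^{-2s}(z-z')^2\big).
\]
As $s\to\infty$, it converges in the Schwartz space. Hence $\cK_s*\cK_s^*$ converges in $L^1$ to a Schwartz function $\phi=\phi^*$, and $\varrho_\tau(\phi)$ is $\hat\vartheta(\tau)^2/\tau$ times an orthogonal projector of rank one. As $\hat\vartheta(\tau)^2/\tau\le1$, the convolution powers of $\phi$ satisfy $\|\phi^{*p}\|_{L^1}\le Cp^C$. For each fixed even $p$, \eqref{heis} gives
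\[
\|P_s\|^{2p}=\|U_h(\phi)\|^p+o(1)=\|U_h(\phi^{*p})\|+o(1)\le Cp^C+o(1).
\]
Taking the $2p$-th root and letting $p\to\infty$ proves the first half of \eqref{contr}.

For the second half it suffices to work in $\pi_t$, uniformly as $\tau=ht\to1$. In our model,
\begin{align*}
\pi_t(\dd_s)\psi&=e^{ist}\psi_s,\qquad\text{where }\psi_s(z)=e^{-s/2}\psi(e^{-s}z),\\
\pi_t(\iota(\xi))F(z)&=|1+hyz|^{-1+2it}\,e^{h\sigma(it-1/2)}\,F\Big(\frac{e^{-h\sigma}z}{1+hyz}+x\Big).
\end{align*}
Let $|\xi|\le S^2$. Taylor's formula on $\{|z|\le S^3\}$ shows that $\pi_t(\iota(\xi))\psi_s$ and $\varrho_\tau(\xi)\psi_s$ differ there by $O(hS^C)$ in $L^2$. Outside this interval both have norm $O(h^\infty)$, by a change of variables. So $P_s$ sends $\psi$ to $e^{ist}\varrho_\tau(\cK_s)\psi_s+o(1)$. By \eqref{schr},
\[
\varrho_\tau(\cK_s)\psi_s(z)=\sqrt{2/\pi}\;\hat\vartheta(\tau)\,e^{-\tau^2z^2}\int e^{-x^2}\psi(e^{-s}z+x)\,dx .
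\]
This converges to $\psi$ in $L^2$ as $\tau\to1$ and $s\to\infty$, which completes the proof of \eqref{contr}.

\end{document}
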